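# Entropy narrows the bands of the Pollicott–Ruelle spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** At high frequency, the Pollicott–Ruelle resonances of a contact Anosov flow lie in vertical bands. Faure and Tsujii bound these bands by the Lyapunov exponents of all invariant measures, and separate them under a pinching condition. We prove sharper bounds for both edges of every band. A measure is now penalized when its entropy is less than half the sum of its positive exponents. In every dimension, this strictly improves Tsujii's essential spectral gap when the least unstable measures are of this kind. It also opens gaps without pinching: on a closed surface with curvature at most $-1$ and topological entropy less than $3/2$, the first band is isolated.

## 1. Introduction.

### 1.1. Problem of the band edges.

Faure's survey [F1] explains how a quantum evolution appears in the correlation functions of an Anosov geodesic flow. The explanation rests on the theorem of Faure and Tsujii [FT], which confines the high-frequency resonances to bands $\gamma_k^-\le\operatorname{Re}z\le\gamma_k^+$. The first band is separated from the others when $\gamma_1^+<\gamma_0^-$.

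The numbers $\gamma_k^\pm$ are extrema over all trajectories, so one atypical closed orbit can destroy the gap. But a wave cannot stay concentrated on an unstable orbit. We show that this dispersion moves the edges inwards by an explicit amount.

### 1.2. Example in geometry.

Consider a closed negatively curved surface whose unstable Lyapunov exponents range over $[\chi_{\min},\chi_{\max}]$. The gap of [FT] is the strip
$$-\tfrac32\chi_{\min}<\operatorname{Re}z<-\tfrac12\chi_{\max},$$
which is empty if $\chi_{\max}\ge3\chi_{\min}$. We obtain a gap that contains this strip and also
$$-\tfrac32\chi_{\min}<\operatorname{Re}z<-h_{\rm top}.$$
The latter does not involve $\chi_{\max}$.

### 1.3. Structure of the paper.

Section 2 states the results and Section 3 treats surfaces. Sections 4 and 5 reduce a resonant state of frequency $\omega$ to finitely many quantum components, with an error $\omega^{-\beta/2+\epsilon}$, where $\beta$ is the Hölder exponent of the Anosov splitting.

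In Section 6 we interpolate between two bounds for the quantum propagator: an $L^2$ bound, and a dispersion bound that loses $\omega^{d/2}$. At parameter $\theta$ the loss is $\omega^{\theta d/2}$, which the error can absorb if $\theta<\beta/d$. Section 7 reaches $\theta=1$ for the rightmost edge. Section 8 is an informal discussion.

## 2. Band structure of the Pollicott–Ruelle spectrum.

### 2.1. Contact Anosov flows.

Let $M$ be a closed connected manifold of dimension $2d+1$, with a smooth contact form $\mathcal A$ whose Reeb field $X$ generates an Anosov flow $\phi^t$. The bundle $H=\ker\mathcal A=E_s\oplus E_u$ is symplectic for $\Omega=d\mathcal A$, and $E_s,E_u$ are Lagrangian. Fix $\lambda>0$ with
$$\|d\phi^t|_{E_s}\|+\|d\phi^{-t}|_{E_u}\|\le Ce^{-\lambda t},\qquad t\ge0 .$$
Let $\beta\in(0,1]$ be a Hölder exponent of $E_s$ and $E_u$. For $d=1$ one can take $\beta=1$ [HK].

Write $e^{tX}f=f\circ\phi^t$ and $S_t\psi=\int_0^t\psi\circ\phi^s\,ds$. Let $V\in C^\infty(M;\mathbb C)$ be a potential; the main case in [F1] is $V=0$. We use two standard facts [FS, DZ].

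* The resolvent $R_V(z)=(z-X-V)^{-1}:C^\infty\to\mathcal D'$ extends meromorphically to $\mathbb C$. Its poles are the *resonances*. Locally in $(z,V)$, the operators $z-X-V$ form a holomorphic Fredholm family on one anisotropic Sobolev space, invertible exactly away from the resonances.
* At a resonance there is a nonzero solution of $(z-X-V)u=0$ whose wave front set lies in the annihilator of $E_s\oplus\mathbb RX$. At other points $z$, the distribution $R_V(z)f$ has this wave front property for every $f\in C^\infty$.

### 2.2. The band edges.

For an invariant probability measure $\mu$, let $h_\mu$ be its entropy, which is affine and upper semicontinuous in $\mu$. Let $\lambda^{\min}_\mu$, $\lambda^{\max}_\mu$ and $\chi_\mu$ be the $\mu$-averages of the smallest, the largest and the sum of the positive Lyapunov exponents. Then
$$\chi_\mu=\int J\,d\mu,\qquad J=\tfrac{d}{dt}\big|_{t=0}\log\big|\det d\phi^t|_{E_u}\big| .$$
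The contact volume $\mu_L$ has $h_{\mu_L}=\chi_{\mu_L}$. The pressure is $\Pr(\psi)=\max_\mu(h_\mu+\int\psi\,d\mu)$.

**Definition 2.1.** For $k\in\mathbb N$ put
$$a_k^+(\mu)=\int\operatorname{Re}V\,d\mu-\tfrac12\chi_\mu-k\lambda_\mu^{\min},\qquad a_k^-(\mu)=\int\operatorname{Re}V\,d\mu-\tfrac12\chi_\mu-k\lambda_\mu^{\max}.$$
The *entropy deficit* of $\mu$ is $\mathsf e(\mu)=\max(0,\tfrac12\chi_\mu-h_\mu)$. For $0\le\theta\le1$ put
$$\gamma_k^+(\theta)=\max_\mu\big(a_k^+(\mu)-\theta\,\mathsf e(\mu)\big),\qquad\gamma_k^-(\theta)=\min_\mu\big(a_k^-(\mu)+\theta\,\mathsf e(\mu)\big).\tag{2.1}$$

The extrema are attained, by semicontinuity. By the semi-uniform subadditive ergodic theorem [SS], the edges of [F1, FT] are $\gamma_k^\pm=\gamma_k^\pm(0)$. The intervals $[\gamma_k^-(\theta),\gamma_k^+(\theta)]$ shrink as $\theta$ grows. They are nonempty because $\mathsf e(\mu_L)=0$.

### 2.3. Main results.

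A set $I\subset\mathbb R$ is a *gap* if there are $C,n$ such that no $z$ with $\operatorname{Re}z\in I$ and $|\operatorname{Im}z|\ge C$ is a resonance, and for these $z$
$$|\langle f_2,R_V(z)f_1\rangle|\le C|\operatorname{Im}z|^n\|f_1\|_{C^n}\|f_2\|_{C^n}.\tag{2.2}$$

**Theorem 2.2.** *Every closed set $I\subset\mathbb R$ that is bounded below and disjoint from*
$$\bigcup_{k\in\mathbb N}\big[\gamma_k^-(\beta/d),\ \gamma_k^+(\beta/d)\big]$$
*is a gap. The constants are uniform when $\operatorname{Im}V$ varies in a bounded subset of $C^\infty(M)$.*

In dimension three, $\beta/d=1$. For the rightmost edge the coefficient $1$ is available in every dimension.

**Theorem 2.3.** *For every $x>\gamma_0^+(1)$, the half-line $[x,\infty)$ is a gap.*

**Remark 2.4.** For $\theta>0$, we have $\gamma_k^+(\theta)<\gamma_k^+$ exactly when every measure maximizing $a_k^+$ has $h_\mu<\chi_\mu/2$. The analogous statement holds for $\gamma_k^-$. The condition is satisfied, for instance, when the extremal measures are carried by finitely many closed orbits.

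For $V=0$,
$$\gamma_0^+(1)=-\tfrac12\min\{\chi_\mu\ ;\ h_\mu\ge\tfrac12\chi_\mu\},\qquad\text{whereas}\qquad\gamma_0^+=-\tfrac12\min_\mu\chi_\mu .$$
Indeed $a_0^+-\mathsf e=h_\mu-\chi_\mu$ when $\mathsf e(\mu)>0$. Mixing $\mu$ with $\mu_L$ increases this quantity until the deficit vanishes.

**Corollary 2.5.** *Suppose that $\{x\}$ is a gap and that no resonance has real part $x$. There is a continuous operator $\Pi_x:C^\infty\to\mathcal D'$, commuting with $X+V$, such that for all smooth $f_1,f_2$*
$$\langle f_2,e^{t(X+V)}(1-\Pi_x)f_1\rangle=O(e^{xt})\quad(t\ge0),\qquad\langle f_2,e^{t(X+V)}\Pi_xf_1\rangle=O(e^{xt})\quad(t\le0).$$
*If $x>\gamma_0^+(1)$, then $\Pi_x$ is the finite sum of the spectral projectors of the resonances with $\operatorname{Re}z>x$.*

Thus, when $x$ lies between the first two bands, correlations are described up to $O(e^{xt})$ by the part $\Pi_x$, whose evolution is also controlled backwards in time.

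### 2.4. Earlier works.

The bound $\gamma_0^+$ is due to Tsujii [T], with another proof by Nonnenmacher and Zworski [NZ2]. The bands are due to Faure and Tsujii [FT]. Cekić and Guillarmou [CG] gave a short proof of a first gap in dimension three, for $\chi_{\max}<2\chi_{\min}$. These edges remain the ones used in recent work [M, F2]. In particular, Faure's construction of a wave generator [F2] assumes $\gamma_1^+<\gamma_0^-$.

The threshold $\chi_\mu/2$ comes from quantum chaos. Anantharaman and Nonnenmacher [AN] combined hyperbolic dispersion with the entropic uncertainty principle, itself an interpolation inequality; see also Rivière [R]. Pressure bounds from dispersion appear in [NZ1, S]. Nonnenmacher [N] obtained gaps for damped waves from a pressure condition on the least damped trajectories. For open partially expanding maps, Faure and Weich [FW] proved a bound on the spectral radius that combines the pressure and $L^2$ mechanisms.

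Our Section 4 is a compact form of the factorization of [FT] into tangential and normal quantum factors. Lemma 5.1 follows the cone method of Baladi and Tsujii [BT].

## 3. Surfaces without pinching.

**Corollary 3.1.** *Let $d=1$ and $V=0$. Every compact subset of $(-\frac32\chi_{\min},-h_{\rm top})$ is a gap. Moreover, for every $\Lambda\ge2$ there is a closed negatively curved surface for which $[-1.4,-1.1]$ is a gap, although $[\gamma_0^-,\gamma_0^+]\supset[-\Lambda,-0.6]$.*

*Proof.* We have $a_0^-+\mathsf e=-\min(\chi_\mu/2,h_\mu)\ge-h_{\rm top}$, and $\gamma_k^+(1)\le-\frac32\chi_{\min}$ for $k\ge1$. Theorem 2.2 gives the first claim.

Take a closed orientable hyperbolic surface and a simple closed geodesic, with collar metric $dr^2+\cosh^2r\,dy^2$. Choose an even $b\in C_c^\infty(-1,1)$ with $b''\ge-1/20$ and $b''(0)=5\Lambda^2$. Replace $\cosh r$ by
$$F(r)=\cosh r+\epsilon^2b(r/\epsilon).$$
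For small $\epsilon$ the curvature $-F''/F$ is at most $-(0.95)^2$, so $\chi_{\min}\ge0.95$. The curve $r=0$ is still a geodesic, and its curvature is at most $-4\Lambda^2$. Hence $\gamma_0^-\le-\Lambda$.

As $\epsilon\to0$ the metric converges uniformly to the hyperbolic one. Since $h_{\rm top}$ equals the volume growth rate of the universal cover [Ma], we get $h_{\rm top}\le1.05$ for small $\epsilon$. The first claim now applies to $[-1.4,-1.1]$. Finally $\chi_{\min}\le\chi_{\mu_L}\le h_{\rm top}$, so $\gamma_0^+\ge-0.6$. ∎

## 4. Microlocal calculus at frequency $\omega$.

In Sections 4–6, $z=x+i\omega$ with $x$ bounded, $\omega\to+\infty$ and $\delta=\omega^{-1/2}$. Negative frequencies follow by complex conjugation. Constants never depend on $\delta$ or on the point $m\in M$. They may depend on a fixed time $T$, unless we say otherwise. Unmarked norms of functions on $M$ are $L^2$ norms for the contact volume.

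Give $H$ a norm that restricts a Riemannian metric on $E_s$ and on $E_u$ and makes them orthogonal. Write $Y=a+b\in E_s\oplus E_u$ and $Z=(Y,s)\in H\times\mathbb R$. We use three smooth radial functions:

* $g$, equal to $1$ on the unit ball and supported in the ball of radius $2$;
* $g_1=g(2\,\cdot)$;
* a probability density $\rho(Z)$ supported in the ball of radius $1/4$.

### 4.1. Rescaled charts.

Darboux's theorem with parameters gives a smooth family of charts $\kappa_m$, defined near $0\in H_m\times\mathbb R$, with
$$\kappa_m(0)=m,\qquad d\kappa_m(0)(y,t)=y+tX,\qquad\kappa_m^*\mathcal A=dt+\tfrac12\Omega(y,dy).$$
For $f\in\mathcal D'(M)$ put $f_m(Z)=e^{-is/\delta}f(\kappa_m(\delta Z))$. Given $T\in\mathbb R$ and $Z_0=(Y_0,s_0)$, we write throughout
$$m_T=\phi^T(m),\qquad A=d\phi^T|_{H_m},\qquad A_s=A|_{E_s},\qquad m'=\kappa_{m_T}(\delta Z_0).$$
We identify $H_{m'}$ with $H_{m_T}$ using a fixed symplectic connection.

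**Lemma 4.1.** *For $|Z|,|Z_0|=O(\delta^{-1/4})$,*
$$(e^{TX}f)_m(Z)=e^{-is_0/\delta+\frac i2\Omega(Y_0,AY)+i\delta r_1}\,f_{m'}(AY-Y_0+\delta r_2,\ s-s_0+\delta r_3).$$
*The $r_j$ are smooth functions of $Y$, bounded with each derivative by $C\langle|Y|+|Z_0|\rangle^3$.*

*Proof.* The map $\kappa_{m'}^{-1}\phi^T\kappa_m$ preserves the contact form. It is therefore $(y,t)\mapsto(F(y),t+\tau(y))$, with $d\tau=\frac12\Omega(y,dy)-\frac12\Omega(F,dF)$. Let $(y_0,t_0)=\delta Z_0$, and let $O_j$ denote terms vanishing to order $j$ in $(y,y_0,t_0)$. Then $F=Ay-y_0+O_2$, so $d\tau=\frac12\Omega(y_0,A\,dy)+O_2$.

For $Z_0=0$ this gives $\tau=O_3$. Hence in general the preimage of the origin is $(A^{-1}y_0+O_2,\ t_0+O_3)$, and
$$\tau=-t_0+\tfrac12\Omega(y_0,Ay)+O_3 .$$
The phase in the statement is $e^{i\tau/\delta^2}$. ∎

Schur's test gives, for $R=O(\delta^{-1/4})$ and with $C$ independent of $T$,
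$$\Big\|m\mapsto\int_{|Z_0|\le R}F(m')\,dZ_0\Big\|\le CR^{2d+1}\|F\|.\tag{4.1}$$

### 4.2. Quantization.

A *symbol* is a measurable family $\varphi_m\in\mathcal S(H_m\times\mathbb R)$ that is bounded in each Schwartz seminorm. It is *Hölder* if it is $\beta$-Hölder in $m$ for each seminorm. Define
$$\operatorname{Op}(\varphi)f(m)=\int f_m(Z)\varphi_m(Z)g(\delta^{1/4}Z)\,dZ,\qquad|f|_q=\big\|m\mapsto\|g_1f_m\|_{H^{-q}}\big\|.$$
For $q\ge0$ we have $|f|_q\le C\|f\|$. Put
$$\varphi\natural\varphi'(Z)=\int\varphi(Z_0)\varphi'(Z-Z_0)e^{-\frac i2\Omega(Y_0,Y)}dZ_0,\qquad\varphi^T_m(Y,s)=\varphi_{m_T}(AY,s).$$

**Lemma 4.2.** *Fix $q\ge0$. The following hold, with constants involving finitely many seminorms.*

1. $\|\operatorname{Op}(\varphi)f\|\le C|f|_q$.
2. $\|\operatorname{Op}(\varphi)\operatorname{Op}(\varphi')f-\operatorname{Op}(\varphi\natural\varphi')f\|\le C\delta^\beta|f|_q$ *if $\varphi'$ is Hölder.*
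3. $\|e^{TX}\operatorname{Op}(\varphi)f-\operatorname{Op}(\varphi^T)e^{TX}f\|\le C\delta|f|_q$.
4. $\operatorname{Op}(\varphi)^\dagger=\operatorname{Op}(\bar\varphi(-\,\cdot))+O_{L^2\to L^2}(\delta^\beta)$ *if $\varphi$ is Hölder.*
5. *$\operatorname{Op}(\varphi)$ commutes with multiplication by a smooth function up to $C\delta|f|_q$, and by a $\beta$-Hölder function up to $C\delta^\beta\|f\|$.*

*Proof.* Insert $1=\int\rho(Z-Z_0)dZ_0$ and use Lemma 4.1 with $T=0$. This gives, for every $N$,
$$|\operatorname{Op}(\varphi)f(m)|\le C_N\int_{|Z_0|\le C\delta^{-1/4}}\langle Z_0\rangle^{-N}\|g_1f_{m'}\|_{H^{-q}}\,dZ_0 .$$
Then (4.1) proves (1). The same argument applies to any Schwartz-bounded test functions supported in $|Z|\le C\delta^{-1/4}$. Changing the cutoffs at that radius costs $O(\delta^\infty)|f|_q$.

For (2), Lemma 4.1 with $T=0$ gives
$$e^{-is_0/\delta}f_{m'}(Z')=e^{-\frac i2\Omega(Y_0,Y')}f_m(Z_0+Z'),$$
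up to corrections of size $\delta$ times a polynomial in the phase and the argument. Also $\varphi'_{m'}-\varphi'_m=O(\delta^\beta|Z_0|^\beta)$. After changing variables, the difference in (2) is the pairing of $f_m$ with a test function that is $O(\delta^\beta)$ in each seminorm. Now apply (1).

Statement (3) follows in the same way from Lemma 4.1 with $Z_0=0$.

The kernel of $\operatorname{Op}(\varphi)$ at $(m,\kappa_m(\delta Z))$ is $\delta^{-2d-1}e^{-is/\delta}\varphi_m(Z)g(\delta^{1/4}Z)$. Exchanging the two points replaces $(Y,s)$ by $(-Y+O(\delta),-s+O(\delta^2))$, with errors polynomial in $Z$. Schur's test then gives (4) and the Hölder case of (5). The smooth case of (5) follows from (1) and Taylor's formula. ∎

### 4.3. The normal factor.

On functions of $y\in E_s(m)$, the Schrödinger representation is
$$\varrho(a+b)\xi(y)=e^{-i\Omega(y+a/2,\,b)}\xi(y+a),\qquad\varrho(Y)\varrho(Y')=e^{-\frac i2\Omega(Y,Y')}\varrho(Y+Y').$$
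Each operator $Q$ with kernel in $\mathcal S(E_s\times E_s)$ equals $\int\varphi_Q(Y)\varrho(Y)dY$ for a unique $\varphi_Q\in\mathcal S(H)$. This correspondence is a topological isomorphism [Fo].

For a family $Q=(Q_m)$ we write $\operatorname{Op}(Q)=\operatorname{Op}(\varphi_Q(Y)\sigma(s))$. Here $\sigma$ is a fixed even probability density in $C_c^\infty(\mathbb R)$, or one of its convolution powers; which power occurs will not matter. In this notation:

* the product $\natural$ becomes the product of operators, and $\bar\varphi(-\,\cdot)$ becomes the adjoint;
* $\varphi^T$ becomes $A^*Q_{m_T}(A^*)^{-1}$, where $A^*\xi=\xi\circ A_s$.

For $a\in E_s$ let $D_a=\partial_a-\frac i2\Omega(Y,a)$. Since $\varrho(Y)\partial_a=D_a\varrho(Y)$,
$$\langle v,\varphi_{Q\partial_a}\rangle=\langle D_av,\varphi_Q\rangle,\qquad v\in\mathcal S'(H).\tag{4.2}$$

## 5. Reduction to finitely many bands.

Let $(z-X-V)u=f\in C^\infty$, where $u$ satisfies the wave front condition of Section 2.1. Put $\mathsf f=\delta^{-n}\|f\|_{C^n}$. Below, "source" denotes a smooth term depending linearly on $f$. Only finitely many norms of such terms are needed, and we take $n$ so large that they are all $O(\delta\,\mathsf f)$.

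The equation gives
$$u=e^{S_TV-zT}e^{TX}u+\text{source},\tag{5.1}$$
and $\partial_su_m=\delta(x-V)u_m+\text{source}$. Let $v_m(Y)=u_m(Y,0)$. For bounded $s$,
$$u_m(Y,s)=(1+O(\delta))\,v_m(Y)+\text{source}.\tag{5.2}$$

Let $T\ge0$. Where $\rho(AY-Y_0,s_0)\ne0$, Lemma 4.1 gives
$$v_m(Y)=c\,e^{\frac i2\Omega(Y_0,AY)}(1+O(\delta))\,v_{m'}\big(AY-Y_0+O(\delta)\big)+\text{source}.\tag{5.3}$$
Here $c$ is independent of $Y$. The $O(\delta)$ terms are smooth, and their derivatives are $O(\delta)$ times a polynomial in $Z_0$. Fix $C_1$, independent of $T$, with $|c|\le e^{C_1T}$ and $\|A\|\le Ce^{C_1T}$.

Multiply (5.3) by $g(Y)\rho(AY-Y_0,s_0)$ and integrate in $Z_0$. This gives
$$gv_m=\int_{|Z_0|\le Ce^{C_1T}}\mathcal L_{m,Z_0}(gv_{m'})\,dZ_0+\text{source},\tag{5.4}$$
where the $\mathcal L_{m,Z_0}$ are weighted composition operators whose weights and maps are bounded in $C^\infty$.

For a covector $\Xi\in H_m^*$, let $\Xi_s,\Xi_u$ be its restrictions to $E_s,E_u$. For a family $w=(w_m)$ put
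$$\|w\|_{N,L}^2=\int_M\int\langle\Xi\rangle^{2N}\langle\Xi_u\rangle^{-2L}|\hat w_m(\Xi)|^2\,d\Xi\,dm .$$

### 5.1. Anisotropic regularity.

**Lemma 5.1.** *There is an integer $r$ such that, for all $q,N\ge0$,*
$$\|gv\|_{N,N+r}\le C_{q,N}\big(\|gv\|_{-q,0}+\mathsf f\big).$$

*Proof.* Let $\mathsf W=\|gv\|_{-q,0}+\mathsf f$. Let $\Gamma_+=\{|\Xi_s|\ge|\Xi_u|\}$ and let $\Gamma_-$ be its complement. Denote by $\mathsf a(R)$ and $\mathsf b(R)$ the $L^2(d\Xi\,dm)$ norms of $\widehat{gv_m}$ on $\Gamma_+\cap\{|\Xi|\ge R\}$ and on $\{|\Xi|\le R\}$.

Fix $T$ so large that $\Xi={}^tA\,\Xi'$ implies $|\Xi_s|\le|\Xi'_s|/8$ and $|\Xi_u|\ge8|\Xi_u'|$. Then:

* if $\Xi\in\Gamma_+$, then $|\Xi_s'|\ge64|\Xi_u'|$ and $|\Xi'|\ge5|\Xi|$;
* if $\Xi'\in\Gamma_-$, then $|\Xi|\ge5|\Xi'|$.

By nonstationary phase, the Fourier kernel of $\mathcal L_{m,Z_0}$ is $O(\langle|\Xi|+|\Xi'|\rangle^{-\infty})$ wherever $|\Xi-{}^tA\Xi'|$ exceeds a fixed fraction of $|\Xi|+|\Xi'|$. On the remaining frequencies we use the $L^2$ bound of $\mathcal L_{m,Z_0}$. With (5.4) and (4.1), this gives
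$$\mathsf a(R)\le C_2\,\mathsf a(2R)+C_{q,N}R^{-N}\mathsf W\quad(R\ge1),$$
$$\mathsf b(R)\le C_2\big(\mathsf b(R/2)+\mathsf a(1)\big)+C_q\mathsf W\quad(R\ge2),$$
where $C_2$ is independent of $q$ and $N$.

The wave front condition makes $\sup_{R\ge1}R^N\mathsf a(R)$ finite for each small $\delta$. If $2^N>2C_2$, the first inequality bounds this supremum by $C\mathsf W$. Since $\mathsf b(2)\le C\mathsf W$, the second inequality gives $\mathsf b(R)\le CR^{r-1}\mathsf W$ for any $r$ with $2^{r-1}>C_2$. Sum over dyadic shells, using $\langle\Xi_u\rangle\asymp\langle\Xi\rangle$ on $\Gamma_-$. ∎

Put $\mathsf N=\|gv\|_{-r,0}+\mathsf f$. It is finite, by the lemma with $q$ large. By (5.2), $|u|_r\le C\mathsf N$, and
$$\operatorname{Op}(Q)u(m)=\langle v_m,g(\delta^{1/4}\cdot)\varphi_Q\rangle+O_{L^2}(\delta\,\mathsf N).\tag{5.5}$$

### 5.2. Solutions are almost polynomial in the normal variable.

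**Lemma 5.2.** *There is $K$ with the following property. For each $\epsilon>0$ and each bounded family $Q$ that annihilates the polynomials of degree at most $K$,*
$$\|\operatorname{Op}(Q)u\|\le C\delta^{\beta-\epsilon}\mathsf N .$$

*Proof.* Choose $K$ with $(K+1)\lambda>(2d+2)C_1$. Let $w_m=g_1D^{K+1}v_m$, with values in $(E_s^*)^{\otimes(K+1)}$. Choose integers $N\ge(r+K+2)/\epsilon$ and $L\ge N+K+1+r$. Lemma 5.1 gives $\|w\|_{N,L}\le C\mathsf N$.

*Step 1: linearization.* Choose a symplectic map $\mathcal I:H_{m_T}\to H_{m'}$ that preserves the splitting and is $O(\delta^\beta)$-close to the identification. In (5.3), drop the $O(\delta)$ terms and replace the argument by $\mathcal I(AY-Y_0)$. This changes the right side by $O(\delta^\beta)$, with a loss of one derivative. The resulting operator intertwines $D_{\mathcal IAa}$ with $D_a$ exactly. Differentiating $K+1$ times, and then inserting the partition of unity, gives
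$$w_m=\int\mathcal L^0_{m,Z_0}w_{m'}\,dZ_0+e_m,\qquad\|e\|_{-r-K-2,\,0}\le C\delta^\beta\mathsf N,$$
where
$$\mathcal L^0w(Y)=c\,g_1(Y)\rho(AY-Y_0,s_0)\,e^{\frac i2\Omega(Y_0,AY)}\ {}^t(\mathcal IA_s)^{\otimes(K+1)}\,w\big(\mathcal I(AY-Y_0)\big).$$
The operator $\mathcal L^0$ preserves the splitting, so it is bounded for $\|\cdot\|_{N,L}$. Hence $\|e\|_{N,L}\le C\mathsf N$. Cutting frequencies at $|\Xi|=\delta^{-\epsilon/(r+K+2)}$, the two bounds on $e$ give
$$\|e\|_{0,L}\le C\delta^{\beta-\epsilon}\mathsf N .$$

*Step 2: contraction.* The norm dual to $\|\langle\Xi_u\rangle^{-L}\hat w\|_{L^2}$ is equivalent to $\sum_{|\nu|\le L}\|\partial_b^\nu\cdot\|_{L^2}$. The map $A$ preserves volume. Both $A^{-1}|_{E_u}$ and the $E_s$-component of $Y_0$ are bounded independently of $T$. Hence the transpose of $\mathcal L^0$ is bounded for this dual norm by $C_{K,L}e^{C_1T-(K+1)\lambda T}$, with $C_{K,L}$ independent of $T$. By (4.1),
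$$\|w\|_{0,L}\le C_{K,L}e^{((2d+2)C_1-(K+1)\lambda)T}\|w\|_{0,L}+C\delta^{\beta-\epsilon}\mathsf N .$$
Taking $T$ large gives $\|w\|_{0,L}\le C\delta^{\beta-\epsilon}\mathsf N$.

*Step 3: conclusion.* The Fourier transform of the kernel of $Q$ in its second variable vanishes to order $K+1$ at the origin. By Taylor's formula, $Q=\sum_{|\nu|=K+1}Q_\nu\partial^\nu$ with bounded families $Q_\nu$.

By (4.2) and (5.5), it remains to pair $D^{K+1}v_m$ with Schwartz functions. Apply Step 1 with $T=0$, replacing the outer cutoff by such a function. This expresses the pairing through the $w_{m'}$, with coefficients decaying rapidly in $Z_0$ and an error $O_{L^2}(\delta^\beta\mathsf N)$. Now use Step 2 and (4.1). ∎

### 5.3. The quantum components.

Let $\eta_m(y)=\pi^{-d/4}e^{-|y|^2/2}$ on $E_s(m)$. Fix a radial Schwartz function $\zeta_0$ on $E_s(m)$ whose Fourier transform equals $1$ near the origin. Let $\ell_k\xi\in\operatorname{Pol}_k(E_s)$ be the term of degree $k$ in the Taylor series of $\xi*\zeta_0$ at $0$. For a polynomial $\xi$, this is its homogeneous part of degree $k$.

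Embed $M$ in a Euclidean space, and extend polynomials on $E_s(m)$ by orthogonal projection. This realizes $\operatorname{Pol}_k(E_s)$ as a $\beta$-Hölder subbundle of a trivial bundle, on which all operators below act componentwise. Define
$$\Psi_k=\operatorname{Op}(\eta\,\ell_k)u,\qquad0\le k\le K .$$

**Lemma 5.3.** *For small $\delta$, $\ \mathsf N\le C\big(\sum_{k\le K}\|\Psi_k\|+\mathsf f\big)$.*

*Proof.* Let $\iota_k$ be the inclusion of $\operatorname{Pol}_k$ in $\mathcal S'(E_s)$. Any $Q$ can be written
$$Q=\sum_{k\le K}\big(Q\iota_k\langle\eta,\cdot\rangle\big)(\eta\,\ell_k)+Q',$$
where $Q'$ annihilates the polynomials of degree at most $K$. Lemmas 4.2 and 5.2 give
$$\|\operatorname{Op}(Q)u\|\le C\Big(\sum_k\|\Psi_k\|+\delta^{\beta-\epsilon}\mathsf N\Big),$$
where $C$ involves finitely many seminorms of $Q$.

Apply this to $\varphi_Q=g\,e^{-i\Xi\cdot Y}$, using measurable orthonormal frames of $H$. The constant grows polynomially in $\Xi$. Integrating in $\Xi$ bounds $\|gv\|_{-q,0}$ by the same right side, for $q$ large. Lemma 5.1 then bounds $\mathsf N$, and the term $\delta^{\beta-\epsilon}\mathsf N$ is absorbed when $\epsilon<\beta$. ∎

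## 6. Dispersion and interpolation.

### 6.1. The quantum propagator.

Let $\mathsf p=\eta\langle\eta,\cdot\rangle$ and $\mathcal B=\operatorname{Op}(\mathsf p)$. For $T$ of either sign, put
$$\tilde\eta=|\det A_s|^{1/2}A^*\eta_{m_T},\qquad c_T=\langle\eta,\tilde\eta\rangle=\prod_j\Big(\frac{2\varsigma_j}{1+\varsigma_j^2}\Big)^{1/2},$$
where the $\varsigma_j$ are the singular values of $A_s$. Symplectic duality gives $|\det A_s|\asymp e^{-S_TJ}$. Hence, uniformly in $T$,
$$c_T^{-1}\le Ce^{\pm S_TJ/2}\qquad\text{for }\pm T>0.\tag{6.1}$$
Define
$$U_T=c_T^{-1}\mathcal Be^{TX}\mathcal B,\qquad W_k=e^{S_TV}|\det A_s|^{1/2}A^*|_{\operatorname{Pol}_k}.$$
We extend the matrix $W_k$ by zero on the orthogonal complement of the subbundle.

**Lemma 6.1.** *There is $C_3$, independent of $T$, such that $\|U_T\|\le C_3$ for $\delta\le\delta(T)$. Moreover*
$$\|(e^{zT}-W_kU_T)\Psi_k\|\le C\delta^{\beta-\epsilon}\mathsf N .$$

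*Proof.* Let $\tilde{\mathsf p}=\tilde\eta\langle\tilde\eta,\cdot\rangle$. Since $\mathsf p\tilde{\mathsf p}\mathsf p=c_T^2\mathsf p$, Lemma 4.2 gives $U_TU_T^\dagger=\operatorname{Op}(\mathsf p)+O(\delta^\beta)$. The norm of $\operatorname{Op}(\mathsf p)$ is bounded independently of $T$.

Write $\approx$ for equality up to $O_{L^2}(\delta^{\beta-\epsilon}\mathsf N)$. Lemma 4.2 and (5.5) give $\mathcal B\Psi_k\approx\Psi_k$. Lemma 4.2 and (5.1) give
$$e^{TX}\Psi_k\approx e^{zT-S_TV}|\det A_s|^{-1/2}\operatorname{Op}\big(\tilde\eta\,\ell_{k,m_T}(A^*)^{-1}\big)u .$$
Applying $c_T^{-1}\mathcal B$ replaces $\tilde\eta$ by $\eta$. The operator $\ell_{k,m_T}(A^*)^{-1}-(A^*)^{-1}\ell_{k,m}$ annihilates polynomials. So Lemma 5.2 yields
$$U_T\Psi_k\approx e^{zT-S_TV}|\det A_s|^{-1/2}(A^*)^{-1}\Psi_k .$$
Multiply by $W_k$. ∎

### 6.2. The dispersion bound.

The function $\varphi_{\mathsf p}$ is a Gaussian. The kernel of $\mathcal B$ is therefore dominated by a constant times the kernel
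$$\mathcal G(m,m')=\delta^{-2d-1}e^{-c\operatorname{dist}(m,m')^2/\delta^2}\,\mathbf 1_{\operatorname{dist}(m,m')\le\delta^{1/2}} .$$

**Lemma 6.2.** *Let $\psi$ be real and continuous, and let $\epsilon>0$. For $\pm T>0$ put $F=\exp\int_0^{|T|}\psi\circ\phi^{\pm t}dt$. There is $C$, independent of $T$, such that for $|T|$ large, $\delta\le\delta(T)$ and all $n\ge1$,*
$$\|(F\,\mathcal Ge^{TX}\mathcal G)^n\|_{L^2\to L^2}\le C\delta^{-d}\big(Ce^{|T|(\Pr(\psi-J)+\epsilon)}\big)^n .$$
*Also $\int_MF\,dm\le Ce^{|T|(\Pr(\psi-J)+\epsilon)}$.*

*Proof.* Reversing the flow does not change $\Pr(\psi-J)$, because $|\det A_s|\asymp e^{-S_TJ}$. So let $T>0$.

For $j=1,2,3$, let $\mathcal C_j$ be the cone of vectors whose component in $E_s\oplus\mathbb RX$ is at most $j$ times their component in $E_u$. Fix a small $r_0$. Call a $d$-dimensional $C^1$ submanifold $\Delta$ *$j$-admissible* if its diameter is at most $r_0$ and $\exp_y^{-1}y'\in\mathcal C_j$ for all $y,y'\in\Delta$. It is then a Lipschitz graph of bounded volume. For $f\ge0$ let $[f]_j=\sup_\Delta\int_\Delta f$, over the $j$-admissible $\Delta$.

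In a chart, $\mathcal G$ is dominated by an average of small translations. These widen the cones only slightly, so
$$[\mathcal Gf]_j\le C[f]_{j+1},\qquad j=1,2.\tag{6.2}$$
Next foliate a chart by parallel admissible disks. Integrating the Gaussian over the $d+1$ transverse directions gives
$$\|\mathcal Gf\|_\infty\le C\delta^{-d}[f]_3.\tag{6.3}$$

Let $\Delta$ be $3$-admissible. Take $r_1<r_0/2$ so small that $\psi$ and $J$ oscillate by at most $\epsilon/4$ on balls of radius $r_1$. Cover $\Delta$ by the Bowen balls $B_T(y_i,r_1)$ centred on a maximal $(T,r_1)$-separated subset of $\Delta$. For $r_1$ small and $T$ large, cone contraction shows that each $\phi^T(\Delta\cap B_T(y_i,r_1))$ is $1$-admissible.

The Jacobian of $\phi^T|_\Delta$ is at least $C^{-1}e^{S_TJ}$. Indeed, the projection onto $E_u$ commutes with $d\phi^T$ and is uniformly invertible on $d$-planes in the cone. Therefore
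$$\int_\Delta F\,e^{TX}f\le Ce^{\epsilon T/2}\sum_ie^{S_T(\psi-J)(y_i)}[f]_1 .$$
The definition of pressure by separated sets gives
$$[Fe^{TX}f]_3\le Ce^{T(\Pr(\psi-J)+\epsilon)}[f]_1.\tag{6.4}$$
Taking $f=1$ and using Fubini's theorem proves the last assertion of the lemma.

For small $\delta$, the kernel of $F\mathcal Ge^{TX}\mathcal G$ is at most twice that of $\mathcal GFe^{TX}\mathcal G$. Apply the $n$th power of the latter to the function $1$. Iterating (6.2) and (6.4), and ending with (6.3), gives the required bound on $L^\infty$. The transposed operator has the same form for the reversed flow, which gives the bound on $L^1$. Schur's test concludes. ∎

### 6.3. Proof of Theorem 2.2.

For $x>\max\operatorname{Re}V+1$ the resolvent is bounded on $L^2$. We may thus suppose that $I$ is compact, at distance at least $5\epsilon_1>0$ from the bands. Put $\theta_0=\beta/d$, take $K$ from Lemma 5.2, and fix $k\le K$.

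*Case $x\ge\gamma_k^+(\theta_0)+5\epsilon_1$.* We have $-\theta_0\mathsf e(\mu)=\min_{0\le\theta\le\theta_0}\theta(h_\mu-\chi_\mu/2)$. The expression in brackets below is affine in each variable and upper semicontinuous in $\mu$. The minimax theorem gives
$$\gamma_k^+(\theta_0)=\min_{0\le\theta\le\theta_0}\ \max_\mu\big[a_k^+(\mu)+\theta(h_\mu-\tfrac12\chi_\mu)\big].\tag{6.5}$$
The inner maximum is Lipschitz in $\theta$. So we can choose $\theta\in(0,\theta_0)$ that attains the minimum within $\epsilon_1$.

Consider the continuous functions
$$\psi_j=\operatorname{Re}V-\tfrac12J+k\,2^{-j}\log\|d\phi^{2^j}|_{E_s}\| .$$
Their $\mu$-averages decrease to $a_k^+(\mu)$. For a decreasing sequence of upper semicontinuous functions on a compact set, the maxima converge to the maximum of the limit. Hence some $\psi=\psi_j$ satisfies
$$\theta\Pr(\psi/\theta-J/2)\le\gamma_k^+(\theta_0)+2\epsilon_1.\tag{6.6}$$
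Cut $[0,T]$ into intervals of length $2^j$, and average over the position of the first cut. This gives $\|W_k\|\le e^\Phi$, where $\Phi=S_T\psi+C$ and $C$ is independent of $T>0$.

Consider the holomorphic family
$$\mathcal K_\zeta=e^{(\zeta/\theta-1)\Phi}\,W_kU_T,\qquad0\le\operatorname{Re}\zeta\le1,\qquad\mathcal K_\theta=W_kU_T .$$
On $\operatorname{Re}\zeta=0$, Lemma 6.1 gives $\|\mathcal K_\zeta^n\|\le C_3^n$. On $\operatorname{Re}\zeta=1$, by (6.1), the operator $\mathcal K_\zeta$ is dominated by
$$Ce^{S_T(\psi/\theta+J/2)}\,\mathcal Ge^{TX}\mathcal G ,$$
so Lemma 6.2 applies. The three lines theorem and (6.6) give
$$\|(W_kU_T)^n\|\le C\delta^{-\theta d}\big(C_4e^{T(\gamma_k^+(\theta_0)+3\epsilon_1)}\big)^n,$$
with $C_4$ independent of $T$. Fix $T$ large, with $C_4e^{-2\epsilon_1T}\le1/2$. Summing the Neumann series gives
$$\|(e^{zT}-W_kU_T)^{-1}\|\le C\delta^{-\theta d}.\tag{6.7}$$

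*Case $x\le\gamma_k^-(\theta_0)-5\epsilon_1$.* Take $T<0$, use the reversed flow, and replace $\psi_j$ by
$$-\operatorname{Re}V+\tfrac12J+k\,2^{-j}\log\|d\phi^{-2^j}|_{E_s}\| .$$
The averages now decrease to $-a_k^-(\mu)$. The same argument, with $-\gamma_k^-(\theta_0)$ in place of $\gamma_k^+(\theta_0)$ and $|e^{zT}|=e^{-x|T|}$, gives (6.7).

*Conclusion.* Only finitely many values $\theta<\beta/d$ have been used. Choose $\epsilon>0$ with $\beta-\theta d\ge2\epsilon$ for all of them. Lemma 6.1 and (6.7) give $\|\Psi_k\|\le C\delta^\epsilon\mathsf N$ for every $k\le K$. By Lemma 5.3, for small $\delta$,
$$|u|_r\le C\mathsf N\le C'\mathsf f .$$

If $f=0$ this forces $u=0$, so $z$ is not a resonance. Now take $u=R_V(z)f$. A partition of unity at scale $\delta$ shows that $|u|_r$ controls a negative Sobolev norm of $u$, up to a power of $\delta$. This proves (2.2). The constants depend on $\operatorname{Im}V$ only through finitely many of its derivatives. ∎

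## 7. The rightmost edge and correlation functions.

### 7.1. Proof of Theorem 2.3.

We now interpolate the exact resolvent in the potential, so there is no approximation error to absorb. Let $\epsilon>0$. By (6.5) with $\theta_0=1$ and $k=0$, choose $\theta\in(0,1]$ with
$$\theta\Pr\big((\operatorname{Re}V-J/2)/\theta-J/2\big)\le\gamma_0^+(1)+\epsilon .$$
Choose a smooth real $V_*$ with $\|V_*-J/2\|_\infty\le\epsilon$. Put
$$V_\zeta=V_*+\frac\zeta\theta(\operatorname{Re}V-V_*)+i\operatorname{Im}V,\qquad p=\Pr(\operatorname{Re}V_1-J).$$
Then $V_\theta=V$ and $\theta p\le\gamma_0^+(1)+2\epsilon$.

For $x\ge x_0:=\gamma_0^+(1)+5\epsilon$, consider
$$z_x(\zeta)=x+i\omega+(\zeta-\theta)p-\epsilon(\zeta-\theta)^2$$
on the rectangle $\mathcal Q=\{0\le\operatorname{Re}\zeta\le1,\ |\operatorname{Im}\zeta|\le L\}$. There
$$\operatorname{Re}z_x(\zeta)\ge p\operatorname{Re}\zeta+2\epsilon+\epsilon(\operatorname{Im}\zeta)^2 .$$
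For $L$ large, and then $|\omega|$ large, $R_{V_\zeta}(z_x(\zeta))$ satisfies (2.2) on $\partial\mathcal Q$, uniformly in $x\ge x_0$:

* On $\operatorname{Re}\zeta=0$, we have $\operatorname{Re}V_\zeta=V_*$. All bands of this potential lie to the left of $\epsilon$, so Theorem 2.2 applies.
* On $\operatorname{Re}\zeta=1$, the last assertion of Lemma 6.2 shows that the Laplace integral defining the resolvent converges, with a uniform bound from $L^\infty$ to $L^1$.
* On $|\operatorname{Im}\zeta|=L$, we have $\operatorname{Re}z_x(\zeta)\ge\max\operatorname{Re}V_\zeta+1$, and the resolvent is bounded on $L^2$.

Fix such an $\omega$. Call $x\ge x_0$ *good* if $z_x(\zeta)$ is not a resonance of $X+V_\zeta$ for any $\zeta\in\mathcal Q$. Large $x$ are good, and the good set is open in $[x_0,\infty)$ by the Fredholm property. For good $x$, the maximum principle extends the boundary estimate to all of $\mathcal Q$, with the same constants.

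Suppose all $x>x_1\ge x_0$ are good. For each $\zeta$, the meromorphic function $R_{V_\zeta}$ stays bounded along $z_x(\zeta)$ as $x\downarrow x_1$. It therefore has no pole at $z_{x_1}(\zeta)$, so $x_1$ is good. Hence every $x\ge x_0$ is good. Evaluating at $\zeta=\theta$ proves the theorem. ∎

### 7.2. Proof of Corollary 2.5.

Put $\mathcal L=X+V$, and take a real $z_0<x$. For every $n$,
$$R_V(z)=\sum_{j<n}\frac{(\mathcal L-z_0)^j}{(z-z_0)^{j+1}}+\frac{R_V(z)(\mathcal L-z_0)^n}{(z-z_0)^n}.$$
Together with (2.2), this shows that
$$\mathcal R(t)=\frac1{2\pi i}\int_{\operatorname{Re}z=x}e^{zt}R_V(z)\,dz$$
is defined from $C^\infty$ to $\mathcal D'$ for $t\ne0$, and is weakly $O(e^{xt})$. It solves $\partial_t\mathcal R=\mathcal L\mathcal R$ for $t\neq0$, and jumps by the identity at $t=0$.

Put $\Pi_x=-\mathcal R(0^-)$. Then $\mathcal R(t)=e^{t\mathcal L}(1-\Pi_x)$ for $t>0$, and $\mathcal R(t)=-e^{t\mathcal L}\Pi_x$ for $t<0$. This proves the two estimates. If $x>\gamma_0^+(1)$, Theorem 2.3 allows the contour to be moved to the right of all resonances, and the residues give $\Pi_x$. ∎

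## 8. Informal discussion.

The edges of [FT] describe the propagator at fixed time, as the frequency tends to infinity. The edges (2.1) also account for times of order $\log\omega$, when a wave concentrated on a set of small entropy has dispersed. This is why one very unstable geodesic cannot close the gap in Corollary 3.1.

There is a price: our resolvent bounds are polynomial, whereas those of [FT] are uniform in their smaller gaps. We do not prove a Weyl law for the newly isolated bands, nor construct the wave generator of [F2] for them. We do not claim that the new edges are optimal. In particular, we do not know whether $\beta/d$ can be replaced by $1$ for the inner edges when $d\ge2$.
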